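\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Area}{\operatorname{Area}}

\begin{document}
\title{On Surfaces which can almost be unfolded onto a plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph*{§1} Euler \cite{E} determined the surfaces which can be unfolded onto a plane. They are swept out by straight lines, consecutive lines being coplanar, and he obtained them as limits of a sheet folded along finitely many lines which do not cross. His hypothesis is an exact equation, and his conclusion is fragile. By the theorem of Nash and Kuiper \cite{NK}, a smooth disc whose metric is uniformly as close to the flat one as we please can be crumpled into an arbitrarily small ball. It is therefore natural to ask in what sense a surface must be nearly flat in order to be nearly one of Euler's. This paper treats the following problem:\\[2mm]
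\textit{To bound the distance from a given surface to the surfaces which can be unfolded, in terms of its metric alone.}\\[2mm]
We give two solutions, an analytical one for graphs and a geometrical one for all immersions of a disc.

\paragraph*{§2} Let $D_r$ be the open disc of radius $r$ about the origin and $D=D_1$. All constants $C$, $c$ and all constants implied by $O(\cdot)$ are absolute. A \emph{folded disc} is a continuous map $\bar D\to\R^3$ which is an affine isometry on each of the pieces into which finitely many disjoint chords cut $\bar D$.

\medskip\noindent\textbf{Theorem 1.} \textit{Let $u\in C^2(\bar D,\R^3)$ be an immersion with induced metric $g$ and Gauss curvature $K$, and let
\[
\delta>\|g-\Id\|_{L^\infty}+\Big(\int_D|K|\,dA\Big)^{1/2}.
\]
Then there is a folded disc $u_0$ with $\|u-u_0\|_{L^\infty}\le C\delta$. One can also take for $u_0$ a smooth isometric immersion of the flat disc $\bar D$.}

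\medskip\noindent For graphs the slopes can be approximated as well.

\medskip\noindent\textbf{Theorem 2.} \textit{For every $v\in C^2(\bar D)$,
\[
\inf_w\Big\{\|v-w\|_{L^\infty}^2+\int_D|\nabla v-\nabla w|^2\Big\}\le C\int_D|\det D^2v|,
\]
where $w$ ranges over the functions in $C^\infty(\bar D)$ with $\det D^2w=0$.}

\medskip\noindent Both estimates hold up to the boundary. Neither assumes a bound on the second fundamental form, a sign of the curvature, or a bound on the slope. Euler's theorem is the limit $\delta\to0$ of Theorem 1 (§20). Both exponents in Theorem 1 are optimal, and in Theorem 2 the $L^2$ norm of the gradient cannot be replaced by any $L^p$ norm with $p>2$ (§§21--22).

\paragraph*{§3} The extensions of Euler's theorem known to us keep the equation exact and weaken the regularity. Hartman and Nirenberg \cite{HN} treated $C^2$ surfaces. Pogorelov \cite{Po} and Korobkov \cite{Ko} treated $C^1$ surfaces whose Gauss image is null or nowhere dense. Kirchheim \cite{Ki} and Pakzad \cite{Pa} treated $W^{2,\infty}$ and $W^{2,2}$. De Lellis and Pakzad \cite{DP} reached the little Hölder class $c^{1,2/3}$, and Li, Pakzad and Schikorra \cite{LPS} its fractional Sobolev counterpart.

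Sharp stability estimates are known for rigid motions \cite{J,FJM} and for round spheres \cite{DM}. Those for isometric immersions of hypersurfaces \cite{AKM,Ba} involve the shape operator. For convex $v$, a uniform estimate of the order given in Theorem 2 comes from Aleksandrov's maximum principle, applied to the convex envelope of the boundary values. We know of no earlier estimate for general surfaces.

Several ideas below are borrowed. The use of omitted values of the Gauss map goes back to \cite{Po,Ko}, and the averaging over positions of a grid to Federer and Fleming. In §6 we use a form of Reilly's identity and of the cotangent formula. The inequality of §10 is a variant, for slopes which are not monotone, of Rio's inequality between the Wasserstein and Zolotarev distances \cite{R,BB}. The coordinates of §12 are Chebyshev's, see \cite{SD}, and §17 uses Hurwitz's proof of the isoperimetric inequality.

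\paragraph*{§4} Both solutions rest on one construction. Suppose that $\bar D$ contains finitely many disjoint, smooth, simple, oriented curves, called \emph{walls}. Each is either a closed curve in $D$, or an \emph{open} wall, which meets $\partial D$ only at its two ends and does so transversally. Let $q$ be a vector function which is locally constant off the walls, with the values $q_\gamma^+$ on the left and $q_\gamma^-$ on the right of the wall $\gamma$. If $U_\gamma$ is the part of the disc to the left of $\gamma$, then
\begin{equation}\label{q}
q=q_0+\sum_\gamma(q_\gamma^+-q_\gamma^-)\,1_{U_\gamma}
\end{equation}
for a constant $q_0$.

Replace each open wall by the \emph{chord} with the same ends. The chords are disjoint, because the ends of disjoint arcs are not linked on the circle. They cut the disc into convex \emph{faces}. For an open wall let $\tilde U_\gamma$ be the part of the disc to the left of its chord. For a closed wall let $\tilde U_\gamma$ be $\emptyset$ if $U_\gamma$ is its inside, and $\bar D$ otherwise. Define $\tilde q$ by \eqref{q} with $\tilde U_\gamma$ in place of $U_\gamma$. Then $\tilde q$ is constant on each face, agrees with $q$ on $\partial D$, and has the values $q_\gamma^\pm$ on the two sides of the chord of $\gamma$.

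Finally let $P$ be an inscribed polygon with very short sides, of which every chord is a diagonal. Triangulate $P$ by diagonals, using all the chords. The \emph{interpolant} $w$ of a map on $\bar D$ is affine on each triangle and agrees with the map at the vertices of $P$. It has no interior vertex, so it is a folded sheet. The task is to choose the walls so that $w$ is close to the given surface.

\subsection*{First Solution, for graphs, by analytical means}

\paragraph*{§5} By homogeneity and approximation, Theorem 2 follows if we bound its left side by $C$ whenever $v$ is smooth and $\int_D|\det D^2v|\le1/10$. Put $p=\nabla v$. For $a\in[0,1]^2$ consider the level curves $\{p_i\in a_i+\Z\}$, $i=1,2$, which we call of \emph{type $i$}. For such a curve $\gamma$ let $V_\gamma=\int_\gamma|dp|$.

The set $p(\bar D)$ has area at most $1/10$, so it meets $a+\Z^2$ only for a set of $a$ of measure at most $1/10$. By the coarea formula the mean of $\sum_\gamma V_\gamma$ over $a$ is at most $1/5$. For almost every $a$ the levels are regular values of $p_i$ and of $p_i|_{\partial D}$. Hence, after subtracting a linear function from $v$, we may take $a=(\frac12,\frac12)$ and assume that the levels are regular and that
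\begin{equation}\label{V}
p(\bar D)\cap\big((\tfrac12,\tfrac12)+\Z^2\big)=\emptyset,\qquad \sum_\gamma V_\gamma\le1 .
\end{equation}
By the first condition, curves of different types are disjoint. We take all these curves as walls, let $q$ be the point of $\Z^2$ nearest to $p$, and let $w$ be the interpolant of $v$. We orient a wall $\{p_i=c\}$ so that $p_i<c$ on its left.

Let $A$ be the initial point of a wall $\gamma$ (any of its points, if it is closed), and $\ell_\gamma$ the first order Taylor polynomial of $v$ at $A$. For $x\in\gamma$, integration by parts gives $(v-\ell_\gamma)(x)=\int_A^x(x-x')\cdot dp(x')$ along $\gamma$. Thus
\begin{equation}\label{plane}
|\nabla(v-\ell_\gamma)|\le V_\gamma,\qquad |v-\ell_\gamma|\le2V_\gamma\qquad\text{on }\gamma,
\end{equation}
however long the wall may be.

\paragraph*{§6} We show first that
\begin{equation}\label{energy}
\int_P|\nabla w-\tilde q|^2\le C .
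\end{equation}
Write $a\times b=a_1b_2-a_2b_1$ for plane vectors, and $\psi=(1-|x|^2)/2$. For a smooth function $z$ put
\[
\omega_z=(x\times\nabla z)\,dz-\psi\,\nabla z\times d\nabla z .
\]
Direct differentiation gives $d\omega_z=(|\nabla z|^2-2\psi\det D^2z)\,dx_1\wedge dx_2$.

Apply Stokes' theorem to $z=v-q\cdot x$ in each region between the walls, and add. The area integrals total $O(1)$. On $\partial D$ we have $\omega_z=(\partial_sz)^2ds$, which contributes $O(1)$. Consider a wall of type 1. On it $\nabla z=(\pm\frac12,b)$ on the left and right sides respectively, with the same function $b=p_2-q_2$. The difference of the two forms along the wall is
\[
b\,d\chi-\psi\,db,\qquad \chi=(x_1^2-x_2^2)/2 .
\]
If the wall runs from $A$ to $B$, the integral of this difference is $J_\gamma+O(V_\gamma)$, where $J_\gamma=b(A)\,(\chi(B)-\chi(A))$. For a closed wall $J_\gamma=0$. Walls of type 2 are treated in the same way, with $J_\gamma$ defined after rotating the coordinates by a right angle. By \eqref{V} we obtain
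\begin{equation}\label{J}
\sum_\gamma J_\gamma=O(1).
\end{equation}

Now apply the same identity to the affine function $z=w-\tilde q\cdot x$ in each triangle. Let $AB$ be an edge with the triangle on its left, $e=B-A$, and $m$ its midpoint. Since $A$ and $B$ lie on the circle, $m\perp e$. So $(-m_2,m_1)=\kappa e$ with $|\kappa|\le1/|e|$, and the edge contributes $\kappa\,(z(B)-z(A))^2$.

The two contributions of a diagonal which is not a chord cancel. A side of $P$ contributes $O(|e|)$, because $|p-\tilde q|\le1$ on the circle. On the two sides of the chord of a wall of type 1, \eqref{plane} gives
\[
z(B)-z(A)=\pm\tfrac12e_1+b(A)e_2+r,\qquad |r|\le2V_\gamma,
\]
with the same $r$. The two sides together contribute $2\kappa e_1e_2\,b(A)+O(V_\gamma)$. But $\chi(B)-\chi(A)=m_1e_1-m_2e_2=2\kappa e_1e_2$, so this is again $J_\gamma+O(V_\gamma)$. The same holds for type 2, and \eqref{energy} follows from \eqref{J}.

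\paragraph*{§7} Next we show that
\begin{equation}\label{sup}
|v-w|\le C\quad\text{on }P.
\end{equation}
Let $\gamma$ be an open wall from $A$ to $B$, and $z=v-\ell_\gamma$. We claim that $|z|\le C$ on its chord. For the moment choose Cartesian coordinates in which the chord lies on $\{x_2=0\}$. Let $x$ be a point of the chord not on $\gamma$. The part $\gamma'$ of $\gamma$ between its last visit to $[A,x]$ and its next visit to $[x,B]$ bounds a Jordan domain together with a segment $S\ni x$ of the chord. The form
\[
\omega'=\partial_1z\,dz-x_2\,\nabla z\times d\nabla z
\]
satisfies $d\omega'=-2x_2\det D^2z\,dx_1\wedge dx_2$. By \eqref{plane} and one integration by parts, $\int_{\gamma'}\omega'=O(V_\gamma^2)$. Stokes' theorem gives $\int_S(\partial_1z)^2\le C$. Since $|z|\le2$ at the ends of $S$, the claim follows.

Now take a face and put $z=v-\tilde q\cdot x$ on it, in the original coordinates. Along the circular arcs of its boundary $|\nabla z|\le1$. Between the ends of a bounding chord $z$ changes by at most $|B-A|+2V_\gamma$, and along the chord it oscillates by at most $C$. The perimeter of the face is at most $2\pi$, so $z$ oscillates by at most $C$ on the whole boundary. By \eqref{V} the function $z-(x_1+x_2)/2$ has no critical point, so it attains its extreme values on the boundary. Hence $z$ oscillates by at most $C$ on the face. The function $w-\tilde q\cdot x$ interpolates values of $z$ there, and \eqref{sup} follows.

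\paragraph*{§8} To compare the gradients, fix a line $\{x_2=y\}$ which meets $P$, avoids its vertices and is transversal to the walls. This allows almost every line $\{x_2=y\}$ that meets $P$. Let $I=[x_-,x_+]$ be its intersection with $\bar D$, and $f=v(\cdot,y)$.

Let $\gamma_1,\dots,\gamma_n$ be the walls of type 1 with one end above the line and one below, numbered from left to right, and let $c_k$ be the value of $p_1$ on $\gamma_k$. Follow $\gamma_k$ from its upper end until it first meets the line, at the abscissa $r_k$. Let $s_k$ be the abscissa at which its chord meets the line. Put $r_0=s_0=x_-$ and $r_{n+1}=s_{n+1}=x_+$. Both sequences increase. On $(s_k,s_{k+1})$ the function $\tilde q_1$ has a constant value $m_k$, and $m_k-m_{k-1}=\pm1$, $c_k=(m_k+m_{k-1})/2$. We claim that
\begin{equation}\label{hair}
\sum_{k=0}^n\int_{r_k}^{r_{k+1}}(q_1-m_k)^2\le C .
\end{equation}

The initial pieces of the $\gamma_k$ cut the part of the disc above the line into regions $\Omega_k$, with bases $I_k=(r_k,r_{k+1})$. The step function $\phi=q_1-m_k$ vanishes near both ends of $I_k$, since $q_1$ is constant along each side of a wall and $q=\tilde q$ on the circle. Let $\xi_j$ be its jump points in $I_k$, $\sigma_j=\pm1$ the jumps, and $t_j=p_1(\xi_j,y)$. The jump of $\phi^2/2$ at $\xi_j$ is $\sigma_j(t_j-m_k)$. Summation by parts therefore gives
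\begin{equation}\label{parts}
\int_{I_k}\Big(\phi\,(f'-m_k)-\tfrac12\phi^2\Big)=-\sum_j\sigma_j\big(f(\xi_j)-t_j\xi_j\big).
\end{equation}
Since $|f'-q_1|\le\frac12$, the left side is at least $\frac14\int_{I_k}\phi^2-\frac14|I_k|$.

We group the $\xi_j$ in pairs. From $\xi_j$ follow the wall upwards into $\Omega_k$. If it returns to the line, it does so in $I_k$, and we pair the two points. Otherwise it ends on the circle. It is then not one of $\gamma_1,\dots,\gamma_n$, so its other end also lies above the line. That end lies on the same upper arc of $\Omega_k$, because walls do not cross. Followed from that end, the wall first meets the line at another point of $I_k$, which we pair with $\xi_j$.

In both cases the two points $\xi,\xi'$ of a pair are joined by an arc $\gamma'$ of one wall, and the wall crosses the line in opposite directions at them. So they have opposite jumps and the same level $t$. Their joint contribution to the right side of \eqref{parts} has absolute value
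\[
\Big|\int_{\gamma'}d(v-tx_1)\Big|=\Big|\int_{\gamma'}p_2\,dx_2\Big|=\Big|\int_{\gamma'}(x_2-y)\,dp_2\Big|\le2\int_{\gamma'}|dp| .
\]
Over all $k$, each point of a wall belongs to at most two of the arcs $\gamma'$, one of each kind. Hence the right sides of \eqref{parts} add up to at most $4$, and \eqref{hair} is proved.

\paragraph*{§9} Let $F$ be the function equal to $m_k$ on $(r_k,r_{k+1})$, and $G$ the function equal to $m_k$ on $(s_k,s_{k+1})$. Thus $G=\tilde q_1(\cdot,y)$, and $\int_I(f'-F)^2\le C$ by \eqref{hair}. Let $\tilde f$ be $w(\cdot,y)$, continued outside $P$ with slope $G$. By \eqref{plane}, both $|v-\ell_{\gamma_k}|$ on $\gamma_k$ and $|w-\ell_{\gamma_k}|$ on its chord are at most $2V_{\gamma_k}$. Hence the numbers
\[
T_k=f(r_k)-\tilde f(s_k)-c_k(r_k-s_k)
\]
satisfy $\sum|T_k|\le4$. The inequality of §10 below now gives
\[
\int_{I\cap P}(\partial_1v-\partial_1w)^2\,dx_1\le C+C\int_{I\cap P}(\partial_1w-\tilde q_1)^2\,dx_1 .
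\]
Integrate over $y$, use \eqref{energy}, and repeat the argument with the coordinates exchanged. This yields $\int_P|\nabla v-\nabla w|^2\le C$.

Choose $\rho<1$ so close to $1$ that $\|v(\rho\,\cdot)-v\|_{C^1}\le1$, and $P$ so fine that its interior contains $\bar D_\rho$. In $\bar D_\rho$ the creases of $w$ are disjoint. Near each of them $w$ is an affine function plus a function of one linear variable. Rounding off these functions changes $w$ arbitrarily little in $L^\infty\cap W^{1,2}$ and gives a smooth function with $\det D^2w=0$. Together with \eqref{sup}, the function $w(\rho\,\cdot)$ then proves Theorem 2, subject to the following problem.

\subsection*{A Problem in one variable}

\paragraph*{§10} \textit{Let $r_0<\dots<r_{n+1}$ and $s_0<\dots<s_{n+1}$ be two partitions of an interval $I$. Let $\sigma_k=m_k-m_{k-1}=\pm1$ and $c_k=(m_k+m_{k-1})/2$. Let $f,\tilde f$ be Lipschitz functions, define $F$, $G$, $T_k$ as in §9, and put $h=f'-F$, $\tilde h=\tilde f'-G$. To show that}
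\[
\int_I(F-G)^2\le C\Big(|I|+\sum_{k=1}^n|T_k|+\int_I(h^2+\tilde h^2)\Big).
\]

\subsection*{Solution}

\paragraph*{§11} Divide the indices $1,\dots,n$ into consecutive blocks. If a block $\beta$ begins at $k_0$, put $\lambda_\beta=|r_{k_0}-s_{k_0}|$, and let $\beta$ consist of those $k$ with $k_0\le k\le n$ for which $r_k-r_{k_0}$ and $s_k-s_{k_0}$ are both at most $\lambda_\beta/10$. Blocks with $\lambda_\beta=0$ play no part. Let $k_1$ be the last index of $\beta$, and put
\[
a_\beta=\max_\beta c_k-\min_\beta c_k,\qquad I_\beta=\big[\min(r_{k_0},s_{k_0}),\ \max(r_{k_0},s_{k_0})+\lambda_\beta/10\big].
\]
We have $F-G=\sum_k\sigma_k(1_{x>r_k}-1_{x>s_k})$. The terms from one block sum to zero outside $I_\beta$. Inside it they sum to a difference of two of the numbers $m_{k_0-1},\dots,m_{k_1}$. Hence
\[
|F-G|\le\sum_\beta(a_\beta+1)1_{I_\beta}.
\]

One of the intervals $[r_{k_0},r_{k_1+1}]$, $[s_{k_0},s_{k_1+1}]$ has length at least $\lambda_\beta/10$. This holds also when $k_1=n$, since $r_{n+1}=s_{n+1}$. Let $E_\beta\subset I_\beta$ be its initial part of length $\lambda_\beta/10$. Almost every point lies in at most two of the sets $E_\beta$, so $\sum\lambda_\beta\le20|I|$. If $M$ is the maximal operator and $\zeta\ge0$, then
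\[
\sum_\beta(a_\beta+1)\int_{I_\beta}\zeta\le C\sum_\beta(a_\beta+1)\int_{E_\beta}M\zeta\le C\Big(\sum_\beta(a_\beta+1)^2\lambda_\beta\Big)^{1/2}\|\zeta\|_{L^2}.
\]
By duality, $\int(F-G)^2\le C|I|+C\sum a_\beta^2\lambda_\beta$.

Fix a block with $a=a_\beta\ge1$, and write $\lambda=\lambda_\beta$. For $j<k$ in the block,
\[
T_k-T_j=\int_{r_j}^{r_k}(f'-c_j)-\int_{s_j}^{s_k}(\tilde f'-c_j)-(c_k-c_j)(r_k-s_k).
\]
Here $|r_k-s_k|\ge\frac9{10}\lambda$, and $|F-c_j|$, $|G-c_j|$ are at most $a+\frac12$ on the respective intervals. Put $H=\int_{r_{k_0}}^{r_{k_1}}|h|+\int_{s_{k_0}}^{s_{k_1}}|\tilde h|$. If $|c_k-c_j|\ge a/2$, it follows that
\[
|T_j|+|T_k|\ge\tfrac{3}{20}a\lambda-H .
\]
Consecutive $c_k$ differ by $0$ or $\pm1$. So the block contains at least $a/4$ disjoint such pairs, namely those with the levels $\min c_k+i$ and $\max c_k-i$, $0\le i\le a/4$. If $H\le a\lambda/10$, we obtain $a^2\lambda\le80\sum_\beta|T_k|$. Otherwise the Cauchy--Schwarz inequality gives
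\[
a^2\lambda\le20\Big(\int_{r_{k_0}}^{r_{k_1}}h^2+\int_{s_{k_0}}^{s_{k_1}}\tilde h^2\Big).
\]
Summation over the blocks solves the problem and completes the proof of Theorem 2.

\subsection*{Second Solution, for all immersions, by geometrical means}

\paragraph*{§12} We turn to Theorem 1. By approximation we may take $u$ smooth, with $u(0)=0$. We may also take $\delta$ smaller than any fixed constant, since otherwise a plane disc will do. Our first step is to choose coordinates in which
\begin{equation}\label{good}
\begin{gathered}
\|g-\Id\|_{L^\infty}\le C\delta^2,\qquad\int_D|K|\,dA\le\delta^2,\\
\text{parallel transport along any arc of $\partial D$ is }\Id+O(\delta^2).
\end{gathered}
\end{equation}
We use John's theorem \cite{J}: if the differential of a $C^1$ map $D_r\to\R^2$, $r\le1$, is everywhere within a sufficiently small $\eta$ of an orthogonal matrix, then the map is injective and within $C\eta$ of an isometry.

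Extend $g$ to a smooth metric on $\R^2$ which is Euclidean outside a compact set, with Christoffel symbols $\Gamma$. Solve
\[
X_{st}+\Gamma(X)(X_s,X_t)=0,
\]
prescribing on the two axes two orthogonal unit speed geodesics through $0$. Picard iteration gives a smooth solution on squares whose size depends only on $g$ and on the first derivatives of the data. The equation says that $X_s$ is parallel along the $t$-lines and $X_t$ along the $s$-lines. Both therefore keep unit length, and the solution continues to the whole plane. Thus
\[
X^*g=ds^2+2\cos\vartheta\,ds\,dt+dt^2,
\]
with $\vartheta=\pi/2$ on the axes. Where $X$ is an immersion, $\vartheta_{st}=-K\sin\vartheta$.

Let $r\le1$ be the largest radius such that $X(\bar D_r)\subset\bar D$ and $|\vartheta-\pi/2|\le2\delta^2$ on $\bar D_r$. By John's theorem $X$ is injective on $D_r$, and $|X-R|\le C\delta$ there for an orthogonal matrix $R$. Integrating $\vartheta_{st}$ over coordinate rectangles with a corner at $0$, we find $|\vartheta-\pi/2|\le\delta^2$ on $\bar D_r$. So either $r=1$ or $X(\bar D_r)$ touches $\partial D$, and in both cases $r\ge1-C\delta$.

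The immersion $r^{-1}u(X(r\,\cdot))$ is within $C\delta$ of $u\circ R$, so we may replace $u$ by it. It satisfies the first line of \eqref{good}. The orthonormal frame whose first vector is $\partial_s$ is within $C\delta^2$ of the standard one and has the connection form $-\vartheta_s\,ds$. Now $|\vartheta_s(s,t)|$ is at most the integral of $|K|\sin\vartheta$ over the vertical chord through $(s,t)$. Hence $\int_{\partial D}|\vartheta_s\,ds|\le2\delta^2$, which gives the second line.

\paragraph*{§13} Let $N$ be the unit normal in the direction of $\partial_1u\times\partial_2u$. Take a maximal $\Lambda\delta$-separated set in the unit sphere, and its Voronoi cells. They have diameter at most $C\delta$, and their edges have total length at most $C/\delta$. For a suitable absolute constant $\Lambda$ they have at most $\delta^{-2}$ vertices.

Rotate this figure at random. The area of $N(\bar D)$, even counted with multiplicity, is at most $\delta^2$. So the probability that $N(\bar D)$ contains a vertex or the antipode of a vertex is at most $1/(2\pi)$. The expected number of preimages of a given point of the figure is at most $\delta^2/(4\pi)$. Almost surely $N$ and $N|_{\partial D}$ are transversal to the edges.

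We can therefore fix a position in which $N$ omits all vertices and their antipodes, the components of the preimage of the edges are walls in the sense of §4, and
\begin{equation}\label{V2}
\sum_\gamma V_\gamma\le C\delta,\qquad\text{where now } V_\gamma=\int_\gamma|dN| .
\end{equation}
Let $q(x)$ be the centre of the cell containing $N(x)$. Then $|N-q|\le C\delta$, and each $\tilde q$ is a unit vector. Since the edges are bisectors,
\begin{equation}\label{bis}
(q_\gamma^+-q_\gamma^-)\cdot N=0\quad\text{on }\gamma,\qquad|q_\gamma^+-q_\gamma^-|\le C\delta .
\end{equation}
For two points $x,x'$ of one wall, integration by parts as in §5 gives
\begin{equation}\label{plane2}
|N(x)\cdot(u(x')-u(x))|\le3V_\gamma .
\end{equation}

\paragraph*{§14} We need a fact about rolling the surface on a plane. Rolling along a path $\sigma$ from $x$ to $x'$ gives an affine isometry $\mathcal H_\sigma:T_{x'}D\to T_xD$, and $\mathcal H_{\sigma\sigma'}=\mathcal H_\sigma\mathcal H_{\sigma'}$. The images of $0$ under the initial parts of $\sigma$ trace out the \emph{development} of $\sigma$.

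\textit{Let $\sigma$ be a piecewise smooth Jordan curve in $\bar D$ without cusps, whose development stays in the ball $|Z|\le R$. Then $|\mathcal H_\sigma Z-Z|\le C(1+R)\int_D|K|\,dA$ for $|Z|\le R$.}

Consider first the boundary of a rectilinear triangle $T$, and sweep $T$ by the segments issuing from the base vertex. Rolling round an element of area produces the rotation by $K\,dA$ about the point of contact. The developments of the segments have length at most $3$. Integration therefore gives
\[
|\mathcal H_{\partial T}Z-Z|\le(3+|Z|)\int_T|K|\,dA .
\]

In general we may assume, by approximation, that $\sigma$ is a simple polygon $z_0z_1\dots z_mz_0$. Triangulate it by diagonals. Write $\sigma_{ij}$ for its part from $z_i$ to $z_j$, and $L_{ij}$ for the loop obtained by closing $\sigma_{ij}$ with a segment. For a triangle $T=z_iz_jz_k$ with $i<j<k$ we have, up to retraced paths,
\[
L_{ik}=(\sigma_{ij}L_{jk}\sigma_{ij}^{-1})\,L_{ij}\,\partial T .
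\]
By induction, $\sigma=L_{0m}$ is a product of loops $\sigma_{0i}\,\partial T\,\sigma_{0i}^{-1}$, one for each triangle. Since $|\mathcal H_{\sigma_{0i}}(0)|\le R$, such a loop moves $Z$ by at most $(3+2R)\int_T|K|\,dA$. A product of isometries moves $Z$ by at most the sum of the amounts by which the factors move it. This proves the assertion.

\paragraph*{§15} Let $\gamma$ be an open wall from $A$ to $B$. Put $L=|B-A|$ and $\Delta=u(B)-u(A)$, and write $\pi_n$ for the orthogonal projection onto $n^\perp$. We claim that
\begin{equation}\label{length}
|\pi_n\Delta|^2\ge L^2-C\delta^2L\qquad\text{for } n=q_\gamma^\pm .
\end{equation}
A unit tangent vector $f$ which is parallel along $\gamma$ satisfies $df=-(f\cdot dN)N$. For $x\in\gamma$, the corresponding component of the development is, by \eqref{plane2},
\[
\int_A^xf\cdot du=f(A)\cdot(u(x)-u(A))+\int_A^x(u(x)-u)\cdot df=f(A)\cdot(u(x)-u(A))+O(V_\gamma^2).
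\]
So the development of $\gamma$ is bounded, and it ends at distance $|\pi_{N(A)}\Delta|+O(\delta^2)$ from the origin. By \eqref{good}, the development of an arc of $\partial D$ from $A$ to $B$ ends at distance $L+O(\delta^2)$. The wall and the arc form a Jordan curve with bounded development. By §14 the two end points differ by $O(\delta^2)$. Therefore
\[
|\pi_{N(A)}\Delta|^2\ge L^2-C\delta^2L .
\]
On the other hand $|\Delta|^2\le(1+C\delta^2)L^2$. Hence $(N(A)\cdot\Delta)^2\le C\delta^2L$. The same bound holds for $(n\cdot\Delta)^2$, since $|n-N(A)|\le C\delta$, and \eqref{length} follows.

Let $w$ be the interpolant of $u$, the sides of $P$ being shorter than $\delta$. At the point $x=(1-t)A+tB$ of the chord,
\[
|u(x)-w(x)|^2=(1-t)|u(x)-u(A)|^2+t|u(x)-u(B)|^2-t(1-t)|\Delta|^2\le C\delta^2 .
\]
Thus
\begin{equation}\label{edges}
|u-w|\le C\delta\quad\text{on all chords and on }\partial P .
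\end{equation}

\paragraph*{§16} The central point is that $w$ has almost as much area as $u$. More precisely, if $P$ is fine enough,
\begin{equation}\label{area}
\int_P\tilde q\cdot(\partial_1w\times\partial_2w)\ge\pi-C\delta^2 .
\end{equation}
Since $q\cdot N\ge1-C\delta^2$, the integral $\int_Dq\cdot(\partial_1u\times\partial_2u)$ has this lower bound. By \eqref{q} and Stokes' theorem, the two integrals differ by
\[
\sum_\gamma(q_\gamma^+-q_\gamma^-)\cdot\mathbf A_\gamma
\]
and by an error which tends to zero as $P$ is refined. Here $\mathbf A_\gamma=\frac12\oint X\times dX$ is the vector area of the space curve $u(\gamma)$, closed by a segment if $\gamma$ is open.

Let $A$ be the initial point of $\gamma$, $E$ the unit vector along $q_\gamma^+-q_\gamma^-$, and $E'=N(A)\times E$. By \eqref{bis}, on the wall
\[
N=\cos\phi\,N(A)+\sin\phi\,E',\qquad\phi(A)=0,\qquad\int_\gamma|d\phi|=V_\gamma .
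\]
Put $h=N(A)\cdot(X-u(A))$ and $y=E'\cdot(X-u(A))$. Then $E\cdot\mathbf A_\gamma=\pm\oint y\,dh$ and $|y|\le3$. On $u(\gamma)$ we have $dh=-\tan\phi\,dy$, so integration by parts gives
\[
\int y\,dh=-\int\tan\phi\;d(y^2/2)=O(V_\gamma).
\]
The closing segment contributes $O(V_\gamma)$ by \eqref{plane2}. The sum above is therefore at most $C\delta\sum V_\gamma\le C\delta^2$ in absolute value, which proves \eqref{area}.

We now move the values of $w$ at the vertices by arbitrarily small amounts, so that no image triangle is degenerate. As there are finitely many vertices, our estimates persist with larger constants, $\Delta$ now meaning $w(B)-w(A)$.

\paragraph*{§17} We shall use the following form of the isoperimetric inequality twice.

\textit{Let $Y:\partial D\to\mathbb C$ be Lipschitz, with $|Y'|^2\le1+\eta$ and signed area at least $\pi(1-\eta)$. Then $\int_{\partial D}|Y'-(ax)'|^2ds\le C\eta$ for some $a\in\mathbb C$ with $|a|=1$.}

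Indeed, the Fourier coefficients satisfy $\sum n^2|a_n|^2\le1+\eta$ and $\sum n|a_n|^2\ge1-\eta$. Hence
\[
\sum_{n\ne1}n^2|a_n|^2\le2\sum(n^2-n)|a_n|^2\le4\eta,\qquad(|a_1|-1)^2\le\big||a_1|^2-1\big|\le5\eta,
\]
which is the assertion.

The triangles of $P$ are joined in the pattern of a tree, so $w$ can be unfolded. That is, there is a continuous map $\Phi:P\to\R^2$, affine and orientation preserving on each triangle, which induces the same metric as $w$. Parametrize the polygon $\Phi(\partial P)$ over $\partial D$, with constant speed between consecutive vertices. The speed is at most $1+C\delta^2$. The signed area is the area of $w$, which is at least $\pi-C\delta^2$ by \eqref{area}. After a rigid motion we therefore have $|\Phi(x)-x|\le C\delta$ at the vertices. Since $\Phi$ is affine on the triangles,
\begin{equation}\label{Phi}
|\Phi(x)-x|\le C\delta\quad\text{on }P .
\end{equation}

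\paragraph*{§18} It remains to extend \eqref{edges} to the interior of the faces. Let $Q$ be the intersection of a face with $P$, $d$ its diameter, and $n$ the value of $\tilde q$ on it.

We begin with the normal component. Along the circular arcs of the face, $n\cdot u$ has derivative $O(\delta)$. Between the ends of a bounding chord it changes by $O(\delta L+V_\gamma)$, by \eqref{plane2}. So $n\cdot w$ oscillates by at most $C\delta$ on $Q$, and by \eqref{edges} the same holds for $n\cdot u$ on $\partial Q$. Let $a$ be a vertex of the Voronoi cell of $n$. The function $a\cdot u$ has no critical point, because $N$ omits $\pm a$. It therefore takes its extreme values on $\partial Q$. Since $|a-n|\le C\delta$, we obtain $|n\cdot(u-w)|\le C\delta$ on $Q$.

For the tangential components, identify $n^\perp$, oriented by $n$, with $\mathbb C$. Define $Y:P\to\mathbb C$ as follows. On $Q$ it is $\pi_nw$. On the part $P_\gamma$ of $P$ beyond a bounding chord it is $\Phi$, followed by the complex affine map which makes $Y$ continuous across that chord. This map has the ratio $\lambda_\gamma=|\pi_n\Delta|/|\Delta|\le1$, and by \eqref{length}
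\[
1-\lambda_\gamma^2\le C\delta^2/L_\gamma,
\]
where $L_\gamma$ is the length of the chord. By \eqref{area}, the signed area enclosed by $Y(\partial P)$ is at least
\[
\pi-C\delta^2-\sum_\gamma(1-\lambda_\gamma^2)\Area(w|_{P_\gamma}).
\]
If the arc beyond the chord has length at most $\pi$, the isoperimetric inequality for the closed curve $\Phi(\partial P_\gamma)$ gives $\Area(w|_{P_\gamma})\le CL_\gamma^2$. These terms add up to at most $C\delta^2\sum L_\gamma\le C\delta^2$. There is at most one other chord. For it $L_\gamma=d$, and its term is at most $C\delta^2/d$.

Hence §17 applies to $Y$ with $\eta=C\delta^2/d$. The vertices of $Q$ lie on an arc of length at most $Cd$. By the Cauchy--Schwarz inequality on this arc, there is a rigid motion $S$ of the plane with $|\pi_nw-S|\le C\sqrt{\eta d}\le C\delta$ at these vertices, and so on all of $Q$. By \eqref{edges}, $|\pi_nu-S|\le C\delta$ on $\partial Q$.

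For a unit vector $e$, the function $(DS\,e)\cdot(\pi_nu-S)$ has derivative at most $C\delta^2$ in the direction $e$, because $|\partial_eu|\le1+C\delta^2$. It is therefore at most $C\delta$ throughout $Q$. As $e$ is arbitrary, $|\pi_nu-S|\le C\delta$ on $Q$. Altogether,
\begin{equation}\label{uw}
|u-w|\le C\delta\quad\text{on }P .
\end{equation}

\paragraph*{§19} All vertices lie on $\partial P$, so $\Phi$ is an orientation preserving local homeomorphism in the interior of $P$. By \eqref{Phi} there is $\rho\ge1-C\delta$ such that $\Phi(\partial P)$ avoids $\bar D_\rho$ and $\Phi$ has degree one over $\bar D_\rho$. Each point of $\bar D_\rho$ thus has exactly one preimage. The map $w\circ\Phi^{-1}$ is continuous on $\bar D_\rho$, and it is an affine isometry between the images of the diagonals, which are disjoint chords of $\bar D_\rho$. By \eqref{Phi} and \eqref{uw}, the folded disc
\[
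u_0(x)=\rho^{-1}w\big(\Phi^{-1}(\rho x)\big)
\]
satisfies $|u-u_0|\le C\delta$ on $\bar D$.

Finally, replace a narrow strip about each crease by a smooth cylindrical strip of the same intrinsic width. This translates the remaining pieces by arbitrarily small amounts and gives a smooth isometric immersion. Theorem 1 is proved.

\subsection*{Consequences and Examples}

\paragraph*{§20} Each piece of a folded disc is the convex hull of its points on the circle. Theorem 1 therefore has the following consequence.

\textit{Every point of $D$ lies on a chord, or in an inscribed triangle, on which $u$ is within $C\delta$ of an affine isometry. In particular $\operatorname{diam}u(\bar D)\ge\sqrt3-C\delta$.}

The second statement holds because such a figure containing the centre has a side of length at least $\sqrt3$. So the crumpled discs of Nash and Kuiper cannot have small total absolute curvature.

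If $u$ is exactly isometric, let $\delta\to0$. Every point then lies in a plane triangle or on a straight line of the surface. The tangent plane is constant along that line, since a null direction of a degenerate second fundamental form belongs to its kernel. This is Euler's theorem.

\paragraph*{§21} Neither term in Theorem 1 can be raised to a higher power. The dilation $u=((1+t)x,0)$ has $K=0$ and $\|g-\Id\|\le3t$ for $0<t\le1$. Its distance from every $1$-Lipschitz map is at least $t$.

The paraboloid $u=(x,\kappa|x|^2/2)$ has $\|g-\Id\|\le\kappa^2$ and $\int|K|\,dA\le\pi\kappa^2$. For a smooth isometric immersion $u_0$, the height of the centre is at least the least height of the boundary. Otherwise all nearby height functions would have interior minima, and the Gauss image would have positive area. The same holds for folded discs by approximation. Hence $\|u-u_0\|_{L^\infty}\ge\kappa/4$.

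\paragraph*{§22} For Theorem 2, take $\varphi\in C_c^\infty(D_{1/4})$ with $\max\partial_1\varphi>1$, and put
\[
v_s(x)=s\,\varphi(x_1/s,x_2),\qquad0<s\le1 .
\]
Then $\int|\det D^2v_s|$ and the area of the set $W=\{\partial_1v_s>1\}\subset D_{1/4}$ are both constant multiples of $s$.

Let $w$ be smooth with $\det D^2w=0$. Choose a regular value $t\in(\frac13,\frac23)$ of $\partial_1w$, and put $E=\{\partial_1w>t\}$. The level curves $\{\partial_1w=t\}$ are rulings, hence chords. So each component of $E$ is convex and reaches the circle. The homothety of ratio $\frac14$ about a point where it does so maps the part of the component in $D_{1/4}$ into its part outside $D_{1/4}$. Hence $|E\cap D_{1/4}|\le16\,|E\setminus D_{1/4}|$.

Either half of $W$ lies outside $E$, or $|E\setminus D_{1/4}|\ge|W|/32$. In both cases $|\partial_1v_s-\partial_1w|\ge\frac13$ on a set of area at least $|W|/32$. Therefore
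\[
\inf_w\|\nabla v_s-\nabla w\|_{L^p}\ge c(\varphi)\,s^{1/p}.
\]
For $p=2$ this is the order given by Theorem 2. For $p>2$ it is not $O(s^{1/2})$, so the exponent $2$ is the largest possible.

\paragraph*{§23} Three limitations should be stated. We have estimated the slopes only for graphs. We have worked on the disc, whose roundness is used in §6 and §17; Theorem 2 passes to ellipses by an affine change of variables, but we have not treated general convex domains. Finally, our hypothesis involves the total absolute curvature of a $C^2$ surface, so the results do not decide the critical Hölder exponent for exact $C^{1,\alpha}$ isometric immersions asked for in \cite{DP}.

\end{document}
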